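\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\Out}{\operatorname{Out}}

\title[Subgroup separability of free-by-cyclic groups]{Subgroup separability of free-by-cyclic groups and other suspensions of hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a torsion-free hyperbolic group, for instance a free group of finite rank, and let $\varphi$ be an outer automorphism of $N$ of infinite order. We prove that $N\rtimes_\varphi\ZZ$ is LERF if and only if $N$ is the fundamental group of a compact surface and a power of $\varphi$ is induced by a pseudo-Anosov homeomorphism.

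This determines all LERF, and all product separable, free-by-cyclic groups, and shows that none of them is hyperbolic. We deduce that a coherent cubulated hyperbolic group of virtual cohomological dimension two is LERF exactly when it is locally quasiconvex. The proof uses separability of quasiconvex virtual joins to find a finite index subgroup with asymmetric Bieri--Neumann--Strebel invariant.
\end{abstract}

\keywords{Subgroup separability, product separability, free-by-cyclic groups, virtual joins, BNS invariant, train track maps}
\subjclass[2020]{20E26, 20F65, 20F67, 20E36}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The cosets of the finite index subgroups of a group $G$ generate its \emph{profinite topology}, and the closed sets of this topology are called \emph{separable}. One says that $G$ is \emph{LERF} when its finitely generated subgroups are separable, and \emph{product separable} when this holds for every product $F_1\cdots F_s$ of finitely generated subgroups. For a (relatively) hyperbolic group there is also the weaker property \emph{QCERF}, which concerns only the finitely generated (relatively) quasiconvex subgroups.

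Minasyan and Mineh \cite{MM} showed that products of finitely generated relatively quasiconvex subgroups are separable in every QCERF relatively hyperbolic group with product separable peripheral subgroups. They deduced product separability for limit groups, Kleinian groups and balanced graphs of free groups with cyclic edge groups. Their proofs meet only one kind of subgroup that is not relatively quasiconvex, namely a virtual fibre of a hyperbolic $3$-manifold.

Hyperbolic groups need not be QCERF \cite{OAIa}, but the cubulated ones are \cite{Agol,HW}. For these groups, what remains to be understood is the separability of subgroups that are not quasiconvex. The basic examples of such subgroups are fibres of suspensions $N\rtimes\ZZ$. We show that $3$-manifolds are the only suspensions of torsion-free hyperbolic groups, with monodromy of infinite order, in which all finitely generated subgroups are separable.

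\subsection{Subgroup separability of suspensions}

\begin{definition}
An outer automorphism $\varphi$ of a group $N$ is \emph{pseudo-Anosov} if $N$ can be identified with the fundamental group of a compact surface so that a positive power of $\varphi$ is induced by a pseudo-Anosov homeomorphism. The surface may have boundary and may be non-orientable.
\end{definition}

\begin{theorem}\label{thm:main}
Let $N$ be a torsion-free hyperbolic group and let $\varphi\in\Out(N)$ have infinite order. The following are equivalent:
\begin{enumerate}
\item[(i)] $N\rtimes_\varphi\ZZ$ is LERF;
\item[(ii)] $N\rtimes_\varphi\ZZ$ is product separable;
\item[(iii)] $\varphi$ is pseudo-Anosov.
\end{enumerate}
\end{theorem}

The new implication is (i)$\Rightarrow$(iii). The principal case is that of \emph{free-by-cyclic} groups, by which we mean groups $F_n\rtimes\ZZ$ with $F_n$ free of finite rank $n\ge1$.

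\begin{corollary}\label{cor:fbc}
A free-by-cyclic group $F_n\rtimes_\varphi\ZZ$ is LERF if and only if $\varphi\in\Out(F_n)$ has finite order or is pseudo-Anosov, and in this case it is product separable. In particular, no hyperbolic free-by-cyclic group is LERF.
\end{corollary}

Several parts of this classification were known.
\begin{itemize}
\item Burns, Karrass and Solitar \cite{BKS} found the first free-by-cyclic group that is not LERF. Leary, Niblo and Wise \cite{LNW} gave hyperbolic examples.
\item Kudlinska \cite{Kud} proved that if $\varphi\in\Out(F_n)$ grows polynomially, then its suspension is LERF exactly when $\varphi$ has finite order.
\item When $\varphi$ is induced by a surface homeomorphism, the answer follows from the work of Agol \cite{Agol}, Wise \cite{WiseQCH}, Niblo and Wise \cite{NW} and Sun \cite{Sun} on $3$-manifolds.
\end{itemize}
To our knowledge it was open whether any hyperbolic free-by-cyclic group is LERF.

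\subsection{Ascending HNN extensions}

A \emph{strictly ascending HNN extension} of a group $B$ is the HNN extension associated with an injective, non-surjective endomorphism of $B$. The image of this endomorphism is never separable in the extension. The central case of Theorem~\ref{thm:main} comes from the following structural statement.

\begin{theorem}\label{thm:iwip}
If $\varphi\in\Out(F_n)$ is fully irreducible and atoroidal, then $F_n\rtimes_\varphi\ZZ$ has a finite index subgroup which is a strictly ascending HNN extension of a finitely generated group.
\end{theorem}

These groups are hyperbolic and virtually special \cite{Bri,HaW,Agol}, and hence QCERF. It is precisely the separability of certain quasiconvex subgroups that we use to construct the non-separable subgroup.

\section{Applications}

\subsection{Groups of dimension two}

Recall that a group is \emph{coherent} if its finitely generated subgroups are finitely presented. A hyperbolic group is \emph{locally quasiconvex} if its finitely generated subgroups are quasiconvex. The next statement is a converse, in dimension two, to the fact that locally quasiconvex QCERF groups are product separable.

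\begin{corollary}\label{cor:dim2}
Let $G$ be a coherent, virtually compact special hyperbolic group of virtual cohomological dimension at most $2$. Then $G$ is LERF if and only if it is product separable, if and only if it is locally quasiconvex.
\end{corollary}

\begin{proof}
All three properties are commensurability invariants, so we may take $G$ torsion-free. If $G$ is locally quasiconvex then it is product separable by \cite{HW} and \cite{Min}, and hence LERF.

Suppose that $G$ is not locally quasiconvex. Its finitely generated subgroups are hyperbolic, by coherence and a theorem of Gersten \cite{Ger}. By \cite[Theorem~A.2]{FLS}, a virtually compact special group with this property is locally quasiconvex unless it has a free-by-cyclic or a (closed surface)-by-cyclic subgroup. A subgroup of the second kind has dimension $3$. Hence $G$ contains a hyperbolic free-by-cyclic group, and Corollary~\ref{cor:fbc} shows that $G$ is not LERF.
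\end{proof}

\subsection{One-relator groups}

\begin{corollary}\label{cor:onerel}
Let $G$ be a hyperbolic, virtually compact special one-relator group.
\begin{enumerate}
\item[(a)] $G$ is LERF if and only if it is locally quasiconvex.
\item[(b)] If $G=\langle a,b\mid w\rangle$, with $w\ne1$, is torsion-free and not cyclic, then $G$ is not LERF.
\end{enumerate}
\end{corollary}

\begin{proof}
One-relator groups are coherent \cite{JL} and have virtual cohomological dimension at most $2$, so (a) follows from Corollary~\ref{cor:dim2}. In (b), all $\ell^2$-Betti numbers of $G$ vanish \cite{DL}. By Kielak's theorem \cite[Theorem~5.4]{Kie}, $G$ is then virtually free-by-cyclic, and Corollary~\ref{cor:fbc} applies.
\end{proof}

The hypotheses on $G$ hold for $C'(1/6)$ relators \cite{WiseSC,Agol}. So a random two-generator one-relator group fails to be LERF with probability tending to $1$; a positive lower bound for this probability was known (see \cite{Kud}). According to the preprint \cite{OAIb}, every hyperbolic one-relator group is virtually compact special.

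\section{Plan of the paper}

\subsection{The asymmetry theorem}

A \emph{free factor system} of a finitely generated group $N$ is a possibly empty set $\cF=\{[A_1],\dots,[A_k]\}$ of conjugacy classes of non-trivial subgroups such that $N=A_1*\dots*A_k*F$ with $F$ free. It is \emph{proper} if $\cF\neq\{[N]\}$. It \emph{carries} the elements and subgroups that are conjugate into some $A_i$, and this orders the free factor systems. The conjugates of the $A_i$ will be called the \emph{factors} of $\cF$.

Most of our work goes into the following statement. Its case $\cF=\emptyset$ is Theorem~\ref{thm:iwip}.

\begin{theorem}[Asymmetry theorem]\label{thm:asym}
Let $N\ne1$ be finitely generated, torsion-free and residually finite, let $\varphi\in\Out(N)$, and put $G=N\rtimes_\varphi\ZZ$. Let $\cF$ be a proper free factor system of $N$, each member of which is fixed by $\varphi$. Suppose that
\begin{enumerate}
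\item[(A1)] no proper $\varphi$-invariant free factor system is strictly larger than $\cF$;
\item[(A2)] $\cF$ carries every $\varphi$-periodic conjugacy class of non-trivial elements;
\item[(A3)] no element of $G\setminus N$ normalises two distinct factors of $\cF$.
\end{enumerate}
Then some finite index subgroup of $G$ is a strictly ascending HNN extension of a finitely generated group. In particular, $G$ is not LERF.
\end{theorem}

Train track maps for $\varphi$ and $\varphi^{-1}$ give two semiflows, running in opposite directions. We prove that one of them has a periodic orbit which is not parallel to any orbit of the other. A virtual join then provides a character of a finite index subgroup which is large on this orbit and small on all orbits of the other semiflow. Perturbing the fibration $G\to\ZZ$ by this character, we leave the Bieri--Neumann--Strebel (BNS) invariant for one sign only.

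The relation between closed orbits and fibred cones goes back to Fried \cite{Fried}. For free-by-cyclic groups it is due to Dowdall, Kapovich and Leininger \cite{DKL}; we prove the form that we need. Liu \cite{Liu} used virtual specialness to detect periodic orbits of pseudo-Anosov flows in the homology of finite covers. Our comparison of the two semiflows is related to the results of Guirardel \cite{Gui}, Handel and Mosher \cite{HM} and Coulbois and Hilion \cite{CH} on the attracting and repelling trees of an automorphism, but does not use them.

\subsection{Section outline}

Part~\ref{part:back} collects the background. In Part~\ref{part:asym}, Section~\ref{sec:char} constructs the characters, Section~\ref{sec:tel} sets up the semiflows, Section~\ref{sec:differ} compares them, and Section~\ref{sec:proofasym} proves Theorem~\ref{thm:asym}. Part~\ref{part:class} deduces Theorem~\ref{thm:main} by induction, using JSJ decompositions and a theorem of Sun.

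\part{Background}\label{part:back}

\section{Preliminaries}

\subsection{Notation}

We write $H\leqslant_fG$ for a subgroup of finite index. Two subsets of a metric space are \emph{parallel} if their Hausdorff distance is finite. Given a homomorphism $\psi\colon G\to\RR$, a real function $h$ on a $G$-set is \emph{$\psi$-equivariant} if $h(gx)=h(x)+\psi(g)$ for all $g$ and $x$. We use the Morse lemma and the local-to-global principle for quasigeodesics in hyperbolic spaces \cite{CDP}.

\subsection{The BNS invariant}

Let $G$ be finitely generated. A non-zero homomorphism $\psi\colon G\to\RR$ belongs to $\Sigma(G)$ if the set $\{\psi\ge0\}$ spans a connected subgraph of the Cayley graph. This does not depend on the finite generating set \cite{BNS}. If $\psi\in\Sigma(G)$ factors through a quotient $\Gamma$ of $G$, then clearly $\psi\in\Sigma(\Gamma)$.

\begin{lemma}\label{lem:crit}
Let $G$ act cocompactly on a connected graph $Y$, with finitely generated vertex stabilisers contained in $\ker\psi$. Let $h$ be a $\psi$-equivariant function on the vertices. Then $\psi\in\Sigma(G)$ if and only if there is $D\geq 0$ such that any two vertices $u,v$ are joined by a path on which $h\ge\min\{h(u),h(v)\}-D$.
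\end{lemma}

\begin{proof}
Choose representatives $v_i$ for the orbits of vertices. Take a finite generating set of $G$ containing generators of their stabilisers $G_{v_i}$ and, for each orbit of edges, an element $s$ such that this orbit contains an edge from some $v_i$ to some $sv_j$. Each coset $gG_{v_i}$ spans a connected subgraph of the Cayley graph on which $\psi$ is constant. Thus paths in either graph can be converted into paths in the other with bounded change of height, and we may assume that $Y$ is the Cayley graph and $h=\psi$.

For $D=0$ the condition is a restatement of the definition. If it holds for some $D$, take a generator $s^{\pm1}$ with $\psi(s^{\pm1})>0$ and connect $u$ to $v$ by way of $us^{\pm k}$ and $vs^{\pm k}$, with $k$ large. This gives the condition for $D=0$.
\end{proof}

\begin{lemma}\label{lem:bns}
If $\psi\colon G\to\QQ$ satisfies $-\psi\in\Sigma(G)$ and $\psi\notin\Sigma(G)$, then $G$ is a strictly ascending HNN extension of a finitely generated group, and is not LERF.
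\end{lemma}

\begin{proof}
By \cite[Section~4]{BNS}, the first condition makes $G$ an ascending HNN extension of a finitely generated subgroup $B\leqslant\ker\psi$, say with $sBs^{-1}\leqslant B$. If equality held then $\ker\psi=B$ would be finitely generated, and both $\pm\psi$ would lie in $\Sigma(G)$. So the inclusion is proper. As $B$ and $sBs^{-1}$ have the same image in every finite quotient of $G$, the latter subgroup is not separable.
\end{proof}

\subsection{Automorphisms of free products}\label{subsec:tt}

Let $N$ and $\cF$ be as in Theorem~\ref{thm:asym}, and let $\Phi$ be an automorphism of $N$ preserving $\cF$. Consider a minimal simplicial $N$-tree $S$ with trivial edge stabilisers, whose non-trivial vertex stabilisers are the factors of $\cF$. A \emph{train track map} for $\Phi$ is a map $f\colon S\to S$ such that
\begin{itemize}
\item $f(nx)=\Phi(n)f(x)$ for all $n\in N$ and $x\in S$;
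\item $f$ sends vertices to vertices, and all of its powers are injective on each edge.
\end{itemize}
It is \emph{irreducible} if for any edges $e,e'$ some path $f^k(e)$, $k\geq 1$, contains a translate of $e'$. In this case $S$ has an invariant metric in which $f$ stretches all edges linearly by the Perron--Frobenius eigenvalue $\lambda\ge1$ of its transition matrix. A segment is \emph{legal} if all powers of $f$ are injective on it.

\begin{theorem}[{\cite{BH,FM}}]\label{thm:tt}
If \textup{(A1)} holds, then every automorphism in the class $\varphi$ has an irreducible train track map on some such tree.
\end{theorem}

\begin{theorem}[Dahmani--Li \cite{DaLi}; Brinkmann \cite{Bri} for $\cF=\emptyset$]\label{thm:dali}
If \textup{(A2)} and \textup{(A3)} hold, then $N\rtimes_\varphi\ZZ$ is hyperbolic relative to the suspensions $A_i\rtimes\ZZ$ of the members of $\cF$.
\end{theorem}

We also use Osin's Dehn filling theorem \cite{Osin}. If $G$ is hyperbolic relative to $G_1,\dots,G_k$, and normal subgroups $K_i\lhd G_i$ avoid a certain finite subset of $G\setminus\{1\}$, then $G/\langle\!\langle K_1,\dots,K_k\rangle\!\rangle$ is hyperbolic relative to the groups $G_i/K_i$.

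\part{Asymmetry of the BNS invariant}\label{part:asym}

\section{Characters from virtual joins}\label{sec:char}

In this section we construct a virtual character which sees a given element but is almost invisible along a given family of lines. It is dual to the translates of one hyperplane. We control these by joining the stabiliser of the hyperplane with a power of the element, as in Gitik's ping-pong theorem \cite{Git}, and separating the join.

\begin{proposition}\label{prop:char}
Let $\Gamma$ be a virtually compact special hyperbolic group acting geometrically on a connected locally finite graph $Y$, and let $g\in\Gamma$ have infinite order. Let $\cL$ be a set of quasigeodesics $c\colon\ZZ\to Y^{(0)}$ with uniform constants. Assume that $\cL$ is invariant under $\Gamma$ and under shifts of the parameter, is closed under pointwise limits, and has no member parallel to an orbit of $\langle g\rangle$.

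Then for every $\varepsilon>0$ there are $\Gamma'\leqslant_f\Gamma$, an integer $n\geq 1$ with $g^n\in\Gamma'$, a homomorphism $\eta\colon\Gamma'\to\ZZ$ with $\eta(g^n)=n$, an $\eta$-equivariant function $\beta\colon Y^{(0)}\to\ZZ$ and a constant $C$ such that
\[
|\beta(c(k))-\beta(c(j))|\le\varepsilon|k-j|+C\quad\text{for all }c\in\cL\text{ and }j,k\in\ZZ.
\]
\end{proposition}

\begin{proof}
Let $\Gamma_0\leqslant_f\Gamma$ act freely and cocompactly on a CAT($0$) cube complex $X$, with special quotient. In particular no element of $\Gamma_0$ exchanges the two sides of a hyperplane. Replacing $g$ by a power only rescales $\eta$ and $\varepsilon$, so assume that $g\in\Gamma_0$. We work in the $1$-skeleton of $X$ and fix a $\Gamma_0$-equivariant quasi-isometry $q\colon Y^{(0)}\to X^{(0)}$.

By \cite{Hag}, $g$ translates a combinatorial geodesic $\alpha$ by some distance $\tau\ge1$. Choose a vertex $o\in\alpha$, let $W$ be the hyperplane dual to the first edge of $[o,go]\subset\alpha$, and let $H$ be its stabiliser in $\Gamma_0$. Then $H$ is quasiconvex, and the carrier of $W$ lies in the $D_0$-neighbourhood of $Ho$ for some $D_0$. Let $E$ be the maximal cyclic subgroup of $\Gamma_0$ containing $g$. The hyperplanes $g^kW$ are distinct, so $H\cap E=1$.

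\medskip\noindent\emph{Step 1: the join $J=\langle H,g^n\rangle$.}
As $H$ is quasiconvex and $H\cap E=1$, the endpoints of $\alpha$ are outside the limit set of $H$. Hence the Gromov products $\langle g^ko,ho\rangle_o$, for $k\in\ZZ$ and $h\in H$, are bounded. Also, $\alpha$ and $h\alpha$ have no common endpoint if $h\in H\setminus\{1\}$. It follows that there is $c_0$ such that every broken line with nodes
\[
g^{a}o,\quad o,\quad ho,\quad hg^bo\qquad(a,b\in\ZZ,\ h\in H\setminus\{1\})
\]
is a $(1,c_0)$-quasigeodesic. (Use the first observation when $d(o,ho)$ is large, and the second for the finitely many remaining $h$.)

Any element of $J\setminus H$ can be written as
\begin{equation}\label{eq:word}
h_0g^{nk_1}h_1\cdots g^{nk_m}h_m,\qquad m\ge1,\quad k_i\neq 0,\quad h_i\in H,\quad h_1,\dots,h_{m-1}\ne1.
\end{equation}
This word defines a broken line starting at $o$, whose subpaths of length at most $n\tau$ are $(1,c_0)$-quasigeodesics by the above. By the local-to-global principle, for all large $n$ these broken lines are quasigeodesics with constants independent of $n$. Consequently $J$ is quasiconvex.

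Moreover, there is $r$, independent of $n$, with the following property. If a geodesic $\gamma$ crosses distinct hyperplanes $jW$ and $j'W$, where $j,j'\in J$, then it passes within $D_0$ of $jHo$ and of $j'Ho$. Hence
\begin{itemize}
\item[$(*)$] the $r$-neighbourhood of $\gamma$ contains a broken line of the form \eqref{eq:word}, translated by an element of $jH$, which ends in $j'Ho$.
\end{itemize}
In particular, $\gamma$ passes within $r$ of both $zo$ and $zg^no$ for some $z\in J$.

\medskip\noindent\emph{Step 2: the choice of $n$.}
We claim that the following hold for all large $n$.
\begin{enumerate}
\item[(a)] The only hyperplanes in $JW$ that cross $\alpha$ are the $g^{nk}W$, $k\in\ZZ$.
\item[(b)] If $c\in\cL$ and $x\in\Gamma_0$, then a geodesic joining two points of $q\circ c$ crosses at most one hyperplane in $xJW$.
\end{enumerate}

For (a), note that there is $L$ such that if a segment of $z\alpha$ of length $L$ lies within $r$ of $\alpha$, then $z\in E$. Take $n\tau\geq L$, and apply $(*)$ to $\alpha$, $W$ and $j'W$. We get an expression \eqref{eq:word} for an element of $j'H$ whose broken line lies within $r$ of $\alpha$, apart perhaps from its first segment. Its first $g$-syllable runs along $h_0\alpha$, so $h_0\in E\cap H=1$. A second $g$-syllable would similarly give $g^{nk_1}h_1\in E$, which is impossible. Thus $j'W=g^{nk_1}W$.

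Suppose that (b) fails for arbitrarily large $n$. By $(*)$ and the Morse lemma, for each such $n$ some $q\circ c$, with $c\in\cL$, has a subpath at uniformly bounded Hausdorff distance from a translate of $[o,g^no]$. Translate the middle of this segment to $o$, shift the parameter and pass to a limit. The result is a member of $\cL$ parallel to an orbit of $\langle g\rangle$, contrary to the hypothesis.

Fix $n$ for which Step 1, (a) and (b) all hold.

\medskip\noindent\emph{Step 3: the character.}
Let $R>n\tau+2D_0$. The quasiconvex subgroup $J$ is separable in $\Gamma_0$ \cite{HW}. So there is $\Gamma'\leqslant_f\Gamma_0$ which contains $J$, and contains no $x\notin J$ with $d(o,xo)\le R$. Then $d(xJo,x'Jo)>R$ whenever $xJ$ and $x'J$ are distinct cosets in $\Gamma'$.

Co-orient the hyperplanes of $\Gamma'W$ invariantly. For a vertex $v$, let $\beta_0(v)$ be the signed number of these hyperplanes separating $o$ from $v$. Then $\eta_0(x)=\beta_0(xo)$ defines a homomorphism $\Gamma'\to\ZZ$, and $\beta_0$ is $\eta_0$-equivariant. By (a) and the choice of $R$, the only hyperplane of $\Gamma'W$ crossing $[o,g^no]$ is $W$. Choosing the co-orientation suitably, we have $\eta_0(g^n)=1$.

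By (b), the hyperplanes of $\Gamma'W$ that cross a geodesic joining two points of $q\circ c$ come from distinct cosets of $J$. They are therefore more than $R-2D_0$ apart. If this geodesic has length $l$, then $\beta_0$ changes along it by at most $1+l/(R-2D_0)$. Since $n$ was fixed before $R$, the maps $\eta=n\eta_0$ and $\beta=n\beta_0\circ q$ have the required properties once $R$ is large enough.
\end{proof}

\section{The two semiflows}\label{sec:tel}

\begin{convention}\label{conv}
Until the end of Section~\ref{sec:proofasym} we assume the hypotheses of Theorem~\ref{thm:asym}. We write $G=\langle N,t\rangle$, where $t^{-1}nt=\Phi(n)$, and define $\chi\colon G\to\ZZ$ by $\chi(N)=0$ and $\chi(t)=1$. The hypotheses also hold for $\varphi^{-1}$. So Theorem~\ref{thm:tt} gives irreducible train track maps $\tilde f_\pm\colon\widetilde S^\pm\to\widetilde S^\pm$ for $\Phi^{\pm1}$, with stretch factors $\lambda_\pm$.
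\end{convention}

\begin{lemma}
We have $\lambda_\pm>1$.
\end{lemma}

\begin{proof}
Suppose that $\lambda_+=1$; the other case is symmetric. The transition matrix is then a permutation matrix. As edge stabilisers are trivial, $\tilde f_+$ is a bijection on edges, and hence an automorphism of the tree. So the action of $N$ extends to $G$, and every edge is fixed by an element of $G\setminus N$.

If $\cF=\emptyset$, then $\varphi$ preserves translation lengths in a free cocompact action. All conjugacy classes are then periodic, against (A2). Otherwise, take two vertices with non-trivial $N$-stabilisers at minimal distance. The vertices between them have finite valence, so an element of $G\setminus N$ fixes both of them. This contradicts (A3).
\end{proof}

\subsection{A hyperbolic quotient}

When $\cF=\emptyset$ one can take $K=1$ in the next lemma.

\begin{lemma}\label{lem:fill}
There is a subgroup $K\leqslant N$, normal in $G$, such that
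\begin{enumerate}
\item[(a)] $\Gamma=G/K$ is hyperbolic and virtually compact special, and $V=N/K$ is virtually free;
\item[(b)] $S^\pm=K\backslash\widetilde S^\pm$ are locally finite trees on which $V$ acts cocompactly, with finite vertex stabilisers and trivial edge stabilisers;
\item[(c)] the induced maps $f_\pm\colon S^\pm\to S^\pm$ are irreducible train track maps with stretch factors $\lambda_\pm$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose characteristic subgroups $A_i'\leqslant_fA_i$, and let $K$ be their normal closure in $N$. It is normal in $G$. The group $V$ is the free product of the finite groups $A_i/A_i'$ and a free group, so $K\cap A_i=A_i'$. As $K$ is generated by elliptic elements, (b) holds. By residual finiteness we may ask that $K$ avoid any given finite set of non-trivial elements carried by $\cF$.

For a suitable such set, Theorem~\ref{thm:dali} and Dehn filling show that $\Gamma$ is hyperbolic relative to virtually cyclic groups, and hence hyperbolic. It is virtually free-by-cyclic, so it is virtually compact special by the theorems of Hagen and Wise \cite{HaW} and Agol \cite{Agol}.

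For (c) we must ensure that the iterated images of edges remain reduced in $S^\pm$. Fix a sign. Let $\partial$ send an oriented edge to the first edge of its image. Up to the action of $N$, the images of edges take finitely many turns $\{e,e'\}$. Every turn taken by an iterated image of an edge is a $\partial$-iterate of one of these.

If $\partial^je$ and $\partial^je'$ lie in different $N$-orbits for all $j\geq 0$, they remain distinct in the quotient. Otherwise, for the least possible $j$ we have $\partial^je'=a\,\partial^je$, where $a\ne1$ fixes a vertex. The later iterates differ by the elements $\Phi^{\pm i}(a)$. As $K$ is $\Phi$-invariant, it is enough to ask that $a\notin K$, and this is a finite number of conditions. The transition matrices are unchanged in the quotient.
\end{proof}

The group $V$ is infinite, since $\lambda_+>1$ forces $S^+$ to be unbounded. It is not virtually cyclic, because $\Gamma$ does not contain $\ZZ^2$. We continue to write $\chi$ for the induced homomorphism $\Gamma\to\ZZ$.

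\subsection{Telescopes, chains and leaves}

For $k\in\ZZ$ put $S^\pm_k=S^\pm\times\{k\}$, and call $k$ the \emph{level}. Define
\[
F_\pm(x,k)=(f_\pm(x),k\pm1),\qquad v\cdot(x,k)=(\Phi^k(v)x,k),\qquad t\cdot(x,k)=(x,k+1),
\]
where $v\in V$. This is an action of $\Gamma$ commuting with $F_\pm$. The \emph{telescope} $Y^\pm$ is the graph made of the trees $S_k^\pm$, together with a vertical edge from each vertex $u$ to $F_\pm(u)$. The same construction for $\widetilde S^\pm$ gives $G$-graphs $\widetilde Y^\pm$, which project onto $Y^\pm$.

Join $Y^+$ to $Y^-$ by one $\Gamma$-orbit of edges, each connecting two vertices of the same level. We obtain a locally finite hyperbolic graph $Y$ on which $\Gamma$ acts geometrically. We write $d$ for its path metric and $d_S$ for the Perron--Frobenius metrics on the trees $S_k^\pm$. By cocompactness, for two points of the same tree a bound on either distance gives a bound on the other.

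\begin{definition}
A \emph{positive chain} is a sequence of edges $e_k\subset S_k^+$, $k\in\ZZ$, with $e_{k+1}\subset F_+(e_k)$. A \emph{negative chain} is a sequence of edges $a_k\subset S^-_k$ with $a_{k-1}\subset F_-(a_k)$. A chain $(e_k)$ is \emph{periodic} if there are $g\in\Gamma$ and $m\ge1$ with $ge_k=e_{k+m}$ for all $k$.

A \emph{leaf} is a sequence $\ell$ of bi-infinite geodesics $\ell_k\subset S_k^+$, $k\in\ZZ$, such that $F_+$ maps $\ell_k$ homeomorphically onto $\ell_{k+1}$.
\end{definition}

Consecutive edges of a chain are at bounded distance, and the level is $1$-Lipschitz. So chains are quasigeodesics of $Y$ with uniform constants. The limit of a chain in $\partial\Gamma$ as $k\to-\infty$ is called its \emph{lower endpoint}. Note that the lower endpoint is the end from which a positive chain flows, and the end towards which a negative chain flows.

\begin{lemma}\label{lem:chains}
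The following hold.
\begin{enumerate}
\item[(a)] There is $D$ such that any parallel chains $(e_k)$ and $(e'_k)$, of either sign, satisfy $d(e_k,e'_k)\le D$ for all $k$. For each $R$ there is $R'$ such that chains with the same lower endpoint and with $d(e_0,e_0')\le R$ satisfy $d(e_k,e_k')\le R'$ for all $k\le0$.
\item[(b)] Every finite or one-sided piece of a chain extends to a chain, and every chain is a pointwise limit of periodic chains.
\item[(c)] There is $\kappa$ with the following property. Suppose that a geodesic $[x,y]$ in a level tree contains a legal segment $\sigma$, and that $\sigma_0$ is obtained from $\sigma$ by removing length $\kappa$ from each end. Then $F_\pm^k(\sigma_0)\subset[F_\pm^kx,F_\pm^ky]$ for all $k\ge0$.
\item[(d)] Every positive chain lies in a leaf.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Morse lemma bounds the Hausdorff distance between the two lines, or rays. If $d(e_k,e'_j)\le\rho$ then $|k-j|\le\rho$, which turns this into a bound on each level.

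(b) By irreducibility, a finite piece $e_i,\dots,e_j$ can be continued until it reaches a translate of its first edge. It then extends periodically. This proves both statements.

(c) The map $F_\pm$ is a quasi-isometry between level trees. So there is $C_0$ such that the image of any geodesic $[x,y]$ lies within $C_0$ of $[F_\pm x,F_\pm y]$. The latter therefore contains $F_\pm(\sigma)$, apart from length $C_0$ at each end. The claim follows by induction if $(\lambda_\pm-1)\kappa\ge C_0$.

(d) As $\lambda_+>1$, some edge lies in the middle of a legal segment of any prescribed length. By irreducibility, so does every edge. Given a chain $(e_k)$, take a legal segment extending distance $j$ on both sides of $e_{-j}$, together with all of its forward images. As $j\to\infty$ these subconverge to a leaf containing the chain.
\end{proof}

Each edge of a leaf $\ell$ lies on a positive chain inside $\ell$. Since $F_+$ expands $\ell$, all of these chains have the same lower endpoint, which we denote by $\xi(\ell)$. As $F_+$ induces bijections between the ends of the level trees, $\ell$ is determined by $\ell_0$. By local finiteness, any sequence of leaves meeting a bounded subset of $S_0^+$ has a convergent subsequence, and $\xi$ is continuous for this convergence.

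\subsection{The limit tree}

For $y\in S_0^-$, let $\pi(y)\in\partial\Gamma$ be the limit of the quasigeodesic ray $(F_-^ky)_{k\ge0}$. The map $\pi$ is $V$-equivariant and continuous on each edge. For an edge $a\subset S_0^-$, the set $I_a=\pi(a)$ consists precisely of the lower endpoints of the negative chains through $a$. Put $T=\pi(S_0^-)$.

\begin{lemma}\label{lem:tree}
The set $T$ has a $V$-invariant metric which makes it an $\RR$-tree, and in which $\pi$ is continuous and maps each edge $a$ isometrically onto $I_a$. All point stabilisers of $V$ in $T$ are finite.
\end{lemma}

\begin{proof}
The decreasing limit
\[
d_\infty(y,y')=\lim_{k\to\infty}\lambda_-^{-k}d_S(F_-^ky,F_-^ky')
\]
is a $0$-hyperbolic pseudometric on $S_0^-$. It is bounded above by $d_S$ and agrees with $d_S$ on edges. Its metric quotient is connected, and so is an $\RR$-tree. We must check that $d_\infty(y,y')=0$ exactly when $\pi(y)=\pi(y')$.

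If $\pi(y)=\pi(y')$, then $d_S(F_-^ky,F_-^ky')$ is bounded, so $d_\infty(y,y')=0$. Conversely, suppose that $d_\infty(y,y')=0$. If $[y,y']$ is a concatenation of $m$ legal segments, then each $[F_-^ky,F_-^ky']$ is a concatenation of at most $m$ legal segments. By Lemma~\ref{lem:chains}(c), none of them is longer than $2\kappa$. So the two rays are parallel.

An infinite subgroup of $V$ contains an element $v$ of infinite order. If $v$ fixed $\pi(y)$, then the ray $(F_-^ky)$ would be parallel to half of an orbit of $\langle v\rangle$. This is impossible, as the level is constant on that orbit.
\end{proof}

\section{The two semiflows have different orbits}\label{sec:differ}

For a pseudo-Anosov homeomorphism, the two semiflows are one flow run in opposite directions. In this section we show that nothing of the kind happens in our setting.

\begin{proposition}\label{prop:differ}
Some periodic chain is not parallel to any chain of the opposite sign.
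\end{proposition}

We start with a finiteness statement. Let $e$ be an edge of $S_0^+$ and let $R\ge0$. Say that a leaf $\ell$ is \emph{$R$-singular at $e$} if $e\subset\ell_0$ and there is a leaf $\ell'$ with
\[
\xi(\ell')=\xi(\ell),\qquad e\not\subset\ell_0',\qquad d_S(e,\ell'_0)\le R.
\]

\begin{lemma}\label{lem:singular}
Only finitely many leaves are $R$-singular at $e$.
\end{lemma}

\begin{proof}
Let $\ell$ and $\ell'$ be as above. Take chains $(e_k)$ in $\ell$ and $(e'_k)$ in $\ell'$, with $e_0=e$ and $d_S(e,e_0')\le R$. By Lemma~\ref{lem:chains}(a), $d_S(e_{-k},e'_{-k})$ is bounded in terms of $R$, for all $k\ge0$.

Fix $k$. Let $\sigma\subset\ell_{-k}$ and $\sigma'\subset\ell'_{-k}$ be the segments of three edges centred at $e_{-k}$ and $e'_{-k}$. The pairs $(\sigma,\sigma')$ that arise fall into at most $M$ orbits under $V$, where $M$ is independent of $k$.

The segment $F_+^k(\sigma)$ contains $e$. The segment $F_+^k(\sigma')$ does not contain $e$, but passes within $R$ of it. Hence $e$ lies within $R$ of an endpoint of the nearest point projection of $F_+^k(\sigma')$ to $F_+^k(\sigma)$. So for a given pair $(\sigma,\sigma')$ there are at most $M'$ possible positions of $e$ in $F_+^k(\sigma)$, where $M'$ depends only on $R$. As $e$ has trivial stabiliser in $V$, there are at most $MM'$ possibilities for the segment $F_+^k(\sigma)$.

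This segment contains the $c\lambda_+^k$-neighbourhood of $e$ in $\ell_0$, where $c>0$ is the least length of an edge. Letting $k\to\infty$, we see that there are at most $MM'$ possibilities for $\ell_0$, and hence for $\ell$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:differ}]
Suppose that the statement is false. By Lemma~\ref{lem:chains}(a), (b) and local finiteness, \emph{every} chain is then within distance $D$, level by level, of a chain of the opposite sign. For an edge $e\subset S_0^+$ put
\[
K_e=\{\xi(\ell)\mid\ell\text{ is a leaf with }e\subset\ell_0\}.
\]
Our assumption, together with Lemma~\ref{lem:chains}(d), has two consequences.
\begin{enumerate}
\item[(1)] $K_e$ is contained in the union of the finitely many arcs $I_a\subset T$ with $d(a,e)\le D$.
\item[(2)] For every edge $a\subset S_0^-$ and every $y\in I_a$, there is a leaf $\ell$ such that $\xi(\ell)=y$ and $\ell_0$ has an edge within distance $D$ of $a$.
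\end{enumerate}

\medskip\noindent\emph{Step 1: each $K_e$ is a finite union of arcs and points of $T$.}
By (1) it is enough to show that $K_e\cap I_a$ is a closed subset of $I_a$ with finite boundary, for each edge $a\subset S_0^-$. It is closed by compactness of the set of leaves through $e$.

Let $y\in K_e$ be a limit of points $y_j\in I_a\setminus K_e$. Choose leaves $\ell^j$ for the $y_j$ as in (2). They do not contain $e$, but pass within a distance $R$ of it that depends only on $e$ and $a$. A subsequential limit $\ell'$ has the same two properties, and $\xi(\ell')=y$. Hence $y=\xi(\ell)$ for a leaf $\ell$ which is $R$-singular at $e$. By Lemma~\ref{lem:singular} there are finitely many such $y$.

\medskip\noindent\emph{Step 2: each direction in $T$ determines a line in $S_0^+$.}
A \emph{direction} at $y\in T$ is a germ of non-degenerate arcs starting at $y$. For a direction $\delta$, let $E(\delta)$ be the set of edges $e\subset S_0^+$ such that $K_e$ contains an arc representing $\delta$. We claim that $E(\delta)$ is the set of edges of a bi-infinite geodesic.

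Every arc of $T$ is covered by finitely many of the $I_a$, so some $I_a$ contains an arc representing $\delta$. Choose distinct points $y_j\ne y$ of this arc, converging to $y$, and leaves $\ell^j$ for them as in (2). We may assume that $\ell^j$ converges to a leaf $\ell$.

If $e\subset\ell_0$, then $y_j\in K_e$ for all large $j$, so $e\in E(\delta)$ by Step~1. Now suppose that $e\in E(\delta)$ but $e\not\subset\ell_0$. For all large $j$ we have $y_j\in K_e$, while $\ell_0^j$ does not contain $e$ and passes within a fixed distance $R$ of it. Thus each of these $y_j$ is the lower endpoint of a leaf which is $R$-singular at $e$, contradicting Lemma~\ref{lem:singular}. So $E(\delta)$ is the set of edges of $\ell_0$.

\medskip\noindent\emph{Step 3: parity.}
By Step 1, $K_e$ is a finite forest. The valence of a point $y$ in $K_e$ is the number of directions $\delta$ at $y$ with $e\in E(\delta)$. Let $Z(y)$ be the set of edges $e$ for which this number is odd. For each $e$, only finitely many $y$ satisfy $e\in Z(y)$.

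By Step 2 some $K_e$ contains a non-degenerate arc, and so has a point $y$ of valence one. Thus $Z(y)\ne\emptyset$. Each vertex of $S_0^+$ lies on only finitely many of the lines $E(\delta)$ with $\delta$ a direction at $y$, and each of these lines has two edges at the vertex. Hence every vertex meets an even number of edges of $Z(y)$. As $S_0^+$ is a tree, $Z(y)$ is infinite.

There are finitely many $V$-orbits of edges. So we can find an edge $e$ and infinitely many $v_i\in V$ with $v_ie\in Z(y)$, that is, with $e\in Z(v_i^{-1}y)$. The points $v_i^{-1}y$ then lie in a finite set, and the stabiliser of $y$ in $V$ is infinite. This contradicts Lemma~\ref{lem:tree}.
\end{proof}

\section{Proof of the asymmetry theorem}\label{sec:proofasym}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
Replacing $\varphi$ by $\varphi^{-1}$ if necessary, we may assume that the chain given by Proposition~\ref{prop:differ} is positive. Let $g\in\Gamma$ translate it, and put $m=\chi(g)>0$. Orient the edges of the level trees invariantly, and evaluate functions on an edge at its initial vertex.

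Apply Proposition~\ref{prop:char} to $g$ and to the set of negative chains, with $\varepsilon=1/(2m)$. We obtain $\Gamma'$, $n$, $\eta$ and $\beta$. For $s\in[0,m]$ define
\[
\psi_s=\chi-s\eta\colon\Gamma'\to\RR,\qquad h_s=\mathrm{level}-s\beta .
\]
The function $h_s$ is $\psi_s$-equivariant, and $\psi_m(g^n)=0$. There is $C_1$ such that, for every negative chain $(a_k)$ and every $s\in[0,m]$,
\begin{equation}\label{eq:neg}
h_s(a_{k-j})\le h_s(a_k)-j/2+C_1\qquad(k\in\ZZ,\ j\ge0).
\end{equation}
In particular $\psi_s\ne0$, for otherwise $h_s$ would be bounded.

\medskip\noindent\emph{Step 1: the choice of $s$.}
Form a finite directed graph as follows. Its vertices are the $\Gamma'$-orbits of edges of the trees $S_k^+$, and its arrows are the $\Gamma'$-orbits of pairs $(e,e')$ with $e'\subset F_+(e)$. Give such an arrow the weight $h_s(e')-h_s(e)$, which is an affine function of $s$ with integer coefficients. Walks in this graph correspond to pieces of positive chains, and closed walks to periodic chains.

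For $s=0$ all cycles have positive weight. For $s=m$ the closed walk corresponding to $g^n$ has weight $0$. There are finitely many simple cycles, so there is a least $s\in(0,m]$ for which one of them has weight $0$, and this $s$ is rational. Fix it, and write $\psi=\psi_s$ and $h=h_s$.

Every walk decomposes into simple cycles and a simple path, and the simple cycles have non-negative weight. So there is $C_2$ such that
\begin{equation}\label{eq:pos}
h(e_j)\le h(e_k)+C_2\quad\text{for every positive chain }(e_k)\text{ and all }j\le k.
\end{equation}
Moreover, $h$ is bounded on some periodic positive chain $(b_k)$. Let $G'\leqslant_fG$ be the preimage of $\Gamma'$, and regard $\psi$ also as a character of $G'$.

\medskip\noindent\emph{Step 2: $-\psi\in\Sigma(G')$.}
Pull $h$ back to $\widetilde Y^-$. The group $G'$ acts cocompactly on this graph. Its vertex stabilisers are finitely generated and have finite image in $\Gamma$, so they lie in $\ker\psi$. We check the condition of Lemma~\ref{lem:crit} for $-h$.

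The forward orbit of a vertex under $F_-$ runs along a negative chain. By \eqref{eq:neg}, $-h$ therefore drops by at most a uniform constant along this orbit. Given vertices $u$ and $v$, flow them to a common level and join their images by a path $p$ in the tree of that level. Every edge of $F_-^j(p)$ is reached from an edge of $p$ by $j$ steps of a negative chain. So, by \eqref{eq:neg}, for large $j$ we have $-h\ge-h(u)$ everywhere on $F_-^j(p)$. The two forward orbits and the path $F_-^j(p)$ give the required path from $u$ to $v$.

\medskip\noindent\emph{Step 3: $\psi\notin\Sigma(G')$.}
It is enough to show that $\psi\notin\Sigma(\Gamma')$, and for this we use the graph $Y^+$. Put $V'=V\cap\Gamma'$. If $\psi$ vanished on $V'$, it would be a multiple of $\chi$. As it vanishes on an element translating $(b_k)$, it would then be zero. Hence $\psi(v)>0$ for some $v\in V'$, and $v$ is loxodromic on $S_0^+$.

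By Lemma~\ref{lem:chains}(d), the edge $b_0$ lies on a legal line. Let $\sigma$ be a segment of this line extending more than $\kappa$ beyond both ends of $b_0$. Let $U_1$ and $U_2$ be the sets of vertices of $S_0^+$ whose nearest points on $\sigma$ are its two endpoints. Each $U_i$ determines a non-empty open set of ends.

The group $V'$ is cocompact on $S_0^+$ and not virtually cyclic, so it acts minimally on the space of ends. Thus a $V'$-conjugate of $v$ has its attracting end in the open set determined by $U_i$. It follows that $h$ is unbounded above on both $U_1$ and $U_2$.

Let $p$ be any path in $Y^+$ from $u_1\in U_1$ to $u_2\in U_2$, and let $k\ge0$ exceed all levels on $p$. Flowing $p$ forward to level $k$ collapses its vertical edges, and gives a path in $S_k^+$ from $F_+^k(u_1)$ to $F_+^k(u_2)$. By Lemma~\ref{lem:chains}(c), this path contains $F_+^k(b_0)$, and hence contains $b_k$. So some non-vertical edge $e$ of $p$ is joined to $b_k$ by a piece of a positive chain. By \eqref{eq:pos},
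\[
h(e)\le\sup_kh(b_k)+C_2<\infty .
\]
This bound is independent of $p$, $u_1$ and $u_2$, whereas $h(u_1)$ and $h(u_2)$ can be arbitrarily large. Lemma~\ref{lem:crit} shows that $\psi\notin\Sigma(\Gamma')$.

\medskip
The theorem now follows from Lemma~\ref{lem:bns}, applied to $G'$ and $\psi$.
\end{proof}

\part{Classification of LERF suspensions}\label{part:class}

\section{Proof of the main theorem}

Throughout this section $N$ is a torsion-free hyperbolic group, $G=N\rtimes_\varphi\ZZ$, and $\chi\colon G\to\ZZ$ is the projection. Replacing $\varphi$ by a positive power amounts to replacing $G$ by a finite index subgroup, and we do so freely. Recall that the centraliser of a non-trivial element of $N$ is infinite cyclic. Also, sufficiently high powers of pairwise non-commuting elements of $N$ freely generate a free group.

\subsection{Two obstructions}

We need the following results.
\begin{itemize}
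\item (Niblo and Wise \cite{NW}) The group $\langle a,b,c,d\mid[a,b],[b,c],[c,d]\rangle$ is not LERF.
\item (Sun \cite{Sun}) An amalgam of the fundamental groups of two orientable finite volume hyperbolic $3$-manifolds, along a non-trivial subgroup which is geometrically finite and of infinite index in both, is not LERF.
\end{itemize}

\begin{lemma}\label{lem:two}
Suppose that $u\in G\setminus N$ normalises subgroups $A,B\leqslant N$ and induces pseudo-Anosov outer automorphisms on both. If $C=A\cap B$ is trivial or cyclic and $\langle A,B\rangle=A*_CB$, then $G$ is not LERF.
\end{lemma}

\begin{proof}
Put $M_1=A\rtimes\langle u\rangle$, $M_2=B\rtimes\langle u\rangle$ and $P=C\rtimes\langle u\rangle$. Then $G$ contains $M_1*_PM_2$. By Thurston's theorem \cite{Thu}, some $M_i^0\leqslant_fM_i$ is the fundamental group of an orientable finite volume hyperbolic $3$-manifold. Put $P'=P\cap M_1^0\cap M_2^0$.

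If $G$ is LERF, then $P'$ is separable, so there are $M_i'\leqslant_fM_i^0$ with $M'_i\cap P=P'$. These subgroups generate $M_1'*_{P'}M_2'$. The group $P'$ is infinite and virtually abelian, so it is geometrically finite and of infinite index in both factors. This contradicts Sun's theorem.
\end{proof}

\subsection{The relatively one-ended case}

\begin{proposition}\label{prop:oneended}
Suppose that $N$ is not cyclic, and that no proper free factor system carries all $\varphi$-periodic conjugacy classes. If $G$ is LERF, then $\varphi$ has finite order or is pseudo-Anosov.
\end{proposition}

\begin{proof}
Any set of conjugacy classes is carried by a unique smallest free factor system, and chains of free factor systems have bounded length. So $N$ is freely indecomposable relative to some finite set of periodic classes. We may assume that $\varphi$ fixes each of these classes.

Take the canonical cyclic JSJ tree of $N$ relative to this finite set. A finite index subgroup of the relative outer automorphism group acts by inner automorphisms on the vertex groups that are not of surface type, and by homeomorphisms on those that are (see \cite{RS} and \cite[Sections~3 and~4]{GL}). Refine the surface vertices by the Nielsen--Thurston decomposition. After passing to a power of $\varphi$, we obtain a $G$-tree $\mathcal T$ with the following properties.
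\begin{itemize}
\item $N$ acts cocompactly and without inversions, and $G$ has the same orbits as $N$.
\item Each edge group $N_e$ is infinite cyclic and is centralised by $G_e$.
\item For each vertex $v$, either $G_v$ acts on $N_v$ by inner automorphisms (then $v$ is called \emph{inert}), or the elements of $G_v\setminus N_v$ induce pseudo-Anosov outer automorphisms of $N_v$.
\end{itemize}
If an edge $e$ has endpoints in different orbits and $N_e=N_w$ for one of its endpoints $w$, collapse the orbit of $e$. This preserves the above properties, so we may assume that there is no such edge.

\medskip\noindent\emph{Case 1: some vertex $v$ is not inert.}
If $\mathcal T=\{v\}$ then $\varphi$ is pseudo-Anosov. Otherwise let $e$ be an edge from $v$ to a vertex $w$, and take $s\in G_e$ with $\chi(s)=1$. We will obtain a contradiction. If $w$ is not inert, then Lemma~\ref{lem:two} applies to $N_v$, $N_w$ and $s$.

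Suppose that $w$ is inert, so that $N_w\ne N_e$. The element $s$ acts on $N_w$ in the same way as some $x\in N_w$. Then $x$ centralises $N_e$, so $x^k\in N_e$ for some $k\ge1$. The element $u=x^{-k}s^k$ lies in $G_e\setminus N$ and centralises $N_w$. Hence $u$ fixes $rv$, and normalises $N_{rv}$, for every $r\in N_w$.

If $N_w$ is cyclic, take any $r\in N_w\setminus N_e$. Then $N_{re}=N_e$ and $re\neq e$, so the action on $\mathcal T$ shows that
\[
\langle N_v,N_{rv}\rangle=N_v*_{N_e}N_{rv}.
\]
If $N_w$ is not cyclic, choose $r\in N_w$ so that $L=\langle N_e,N_{re}\rangle$ equals $N_e*N_{re}$. The edges $e$ and $re$ lie in different $L$-orbits, since their stabilisers are not conjugate in $L$. Therefore
\[
\langle N_v,N_{rv}\rangle=N_v*_{N_e}L*_{N_{re}}N_{rv}=N_v*N_{rv}.
\]
In both situations Lemma~\ref{lem:two} shows that $G$ is not LERF.

\medskip\noindent\emph{Case 2: all vertices are inert.}
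Some $N_v$ is not cyclic, since otherwise $N$ would commensurate an infinite cyclic subgroup. For each such $v$ there is a unique $t_v\in G$ which centralises $N_v$ and has $\chi(t_v)=1$. By uniqueness, $t_{xv}=xt_vx^{-1}$ for all $x\in N$. So if all the $t_v$ coincide, they centralise $N$ and $\varphi$ is trivial.

Otherwise choose $v$ and $w$ with $t_v\ne t_w$, at minimal distance. The vertices between them have cyclic $N$-stabilisers, so $N_v\cap N_w$ contains an element $c_0\ne1$. Both $t_v$ and $t_w$ fix $c_0$, so they centralise its infinite cyclic centraliser in $N$. This centraliser contains $c=t_v^{-1}t_w\ne1$.

Pick $x\in N_v$ and $y\in N_w$ such that $x$, $c$ and $y$ pairwise do not commute. Take $k$ so large that $x^k$, $c^k$ and $y^k$ freely generate a free group $F$. The element $t_v^k$ commutes with $x^k$ and $c^k$, and $t_w^k=t_v^kc^k$ commutes with $y^k$. Hence $t_v^k$ normalises $F$, and
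\[
F\rtimes\langle t_v^k\rangle=\bigl\langle x^k,t_v^k,t_w^k,y^k\ \big|\ [x^k,t_v^k],\ [t_v^k,t_w^k],\ [t_w^k,y^k]\bigr\rangle .
\]
This is the group of Niblo and Wise, so $G$ is not LERF, a contradiction.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\varphi$ is pseudo-Anosov, then $G$ is virtually a finitely generated Kleinian group \cite{Thu}. It is therefore product separable by \cite[Theorem~2.2]{MM}. So (iii) implies (ii), and clearly (ii) implies (i).

It remains to prove that if $G$ is LERF, then $\varphi$ has finite order or is pseudo-Anosov. We use induction on the number of freely indecomposable factors of $N$. The claim is clear for cyclic $N$. By Proposition~\ref{prop:oneended}, we may assume that some proper free factor system carries all $\varphi$-periodic conjugacy classes. We will derive a contradiction.

The smallest such system is $\varphi$-invariant. Enlarge it to a system $\cF$ which is maximal among the proper $\varphi$-periodic free factor systems, and pass to a power of $\varphi$ fixing each member of $\cF$. Then (A1) and (A2) hold. The group $N$ is residually finite because $G$ is LERF. By Theorem~\ref{thm:asym}, condition (A3) must fail. So some $u\in G\setminus N$ normalises two distinct factors $A$ and $B$ of $\cF$.

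Any two distinct factors of $\cF$ generate their free product, because they fix distinct vertices in a tree with trivial edge stabilisers. The groups $A$ and $B$ are proper free factors of $N$, and $A\rtimes\langle u\rangle$ and $B\rtimes\langle u\rangle$ are LERF. By induction, $u$ induces on each of $A$ and $B$ an outer automorphism that has finite order or is pseudo-Anosov. In the finite order case a power of $u$ acts as an inner automorphism of the factor, and so fixes a non-trivial element of it. Replace $u$ by such a power. Up to exchanging $A$ and $B$, there are three possibilities.
\begin{itemize}
\item $u$ fixes non-trivial elements $a\in A$ and $b\in B$. Then $ab$ represents a periodic conjugacy class not carried by $\cF$, against (A2).
\item $u$ is pseudo-Anosov on both $A$ and $B$. This contradicts Lemma~\ref{lem:two}.
\item $u$ is pseudo-Anosov on $A$ and fixes a non-trivial $b\in B$. Then $u$ also normalises the factor $bAb^{-1}\ne A$, and is pseudo-Anosov on it. Again this contradicts Lemma~\ref{lem:two}.
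\end{itemize}
Each possibility is ruled out, which completes the induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:fbc}]
If $\varphi$ has finite order, then the suspension is virtually $F_n\times\ZZ$, which is product separable by a theorem of You \cite{You}. Theorem~\ref{thm:main} covers all other $\varphi$.

If $\varphi$ has finite order or is pseudo-Anosov, then a power of $\varphi$ fixes a non-trivial conjugacy class. In the second case, take a boundary curve of the surface. The suspension then contains $\ZZ^2$ and is not hyperbolic.
\end{proof}

\begin{remark}
Our arguments use trees for the fibre. They do not apply to a hyperbolic group that maps onto $\ZZ$ with a kernel which is finitely generated but not hyperbolic. In particular, we do not know whether coherence can be omitted from Corollary~\ref{cor:dim2}.
\end{remark}

\end{document}
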